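\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\spt}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Partial regularity for minimizing discs]{Partial regularity for minimizing discs of elliptic parametric integrals in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

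\begin{abstract}
For conformally parametrized minimizers $u\in W^{1,2}(\Omega;\R^n)$, $\Omega\subset\R^2$, of elliptic parametric integrals
\[
\int_\Omega F(u,D_1u\wedge D_2u)\,dx
\]
we prove that, for some $s>0$, $u$ is a $C^{1,s}$ immersion outside a relatively closed set $\Sigma$ which carries no area and satisfies $\dim_{\cH}u(\Sigma)\le\frac{2}{1+s}<2$. The codimension is arbitrary, and neither closeness to the area integrand nor a perfect dominance function is assumed. The result applies to least area discs in smooth Finsler manifolds. An example with a smooth, uniformly convex integrand shows that $\Sigma$ itself can have positive Lebesgue measure.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the interior regularity of disc type solutions of Plateau's problem for general parametric integrals.

Let $n\ge3$ and let $\Omega\subset\R^2$ be a bounded domain. We study minimizers $u:\Omega\to\R^n$ of
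\begin{equation}\label{func}
\cF(u)=\int_\Omega F(u,D_1u\wedge D_2u)\,dx ,
\end{equation}
where $F(y,z)$ is positively homogeneous of degree one in $z$, comparable to $|z|$, and elliptic. Such integrals are also called Cartan functionals. Since $\cF$ is invariant under changes of parameters, one imposes the conformality relations
\begin{equation}\label{conf}
|D_1u|=|D_2u|,\qquad \langle D_1u,D_2u\rangle=0\qquad\text{a.e. in }\Omega .
\end{equation}

The existence theory for \eqref{func} is classical, see \cite[Chapter 9]{Morrey}. For convex integrands, Hildebrandt and von der Mosel \cite{HM1} obtained conformal solutions of Plateau's problem which are H\"older continuous and belong to $W^{1,q}_{loc}$ for some $q>2$. In \cite{HM2} they proved $W^{2,2}_{loc}\cap C^{1,\sigma}_{loc}$ regularity, provided that $F$ has a so-called perfect dominance function. They constructed such functions when $F$ contains a sufficiently large multiple of the area integrand \cite{HM3}, and left open the regularity problem for a general elliptic integrand. In three dimensions, White \cite{White} found smooth embedded minimizers for even integrands under a convexity condition on the position of the boundary curve.

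The situation in Finsler geometry is similar. Least area discs exist and are H\"older continuous by the work of Lytchak and Wenger \cite{LW1}, see also \cite{OM,PM}, while the differentiability result of \cite{OM} requires a metric close to the Euclidean one. The regularity theory of geometric measure theory \cite{Almgren,Federer} does not cover these problems. It concerns minimizers among surfaces of arbitrary topological type, and a minimizing disc need not be one of them.

We prove partial regularity for all elliptic integrands, in every codimension. A conformal minimizer $u$ is a $C^{1,s}$ immersion, and a smooth one if $F$ is smooth, outside a relatively closed set $\Sigma$ with
\[
\int_\Sigma|Du|^2\,dx=0\qquad\text{and}\qquad \dim_{\cH}u(\Sigma)\le\frac2{1+s}<2 .
\]
Up to a change of parameters, the same holds for least area discs in Finsler manifolds, both for the Busemann--Hausdorff and for the Holmes--Thompson area.

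It is necessary to measure the singular set on the surface, and not in the parameter domain. We construct a smooth, uniformly convex integrand and a smooth Jordan curve with two conformal solutions of the following kind. One is constant on an open set. The other fails to be smooth near every point of an arc of positive Lebesgue measure. Minimal discs which collapse a continuum were known in singular metric spaces \cite{LW2,CR}.

The proof starts from the observation, taken from \cite{HM2}, that a conformal minimizer also minimizes every integral which dominates $\cF$ and agrees with it on conformal maps. We use a dominating integrand which is strongly quasiconvex, but in general not smooth at matrices of rank less than two. Near non-zero conformal matrices the methods of Evans \cite{Evans} and of Acerbi and Fusco \cite{AF} apply. Near degenerate matrices we use \eqref{conf} instead. Together this gives a Caccioppoli inequality whose constant is the same for \emph{all} affine maps. That inequality improves itself to a fractional differentiability estimate for $Du$. At a singular point the excess controls the whole energy at every small scale, so the area near $\Sigma$ decays like a power.

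Fractional differentiability was used to estimate singular sets by Mingione \cite{Mingione}. For non-parametric quasiconvex integrals, Kristensen and Mingione \cite{KM} obtained a dimension bound for Lipschitz minimizers by combining the Caccioppoli inequality with a square function estimate. This idea also underlies Section~\ref{sec:frac}. The Lipschitz assumption was recently removed by De Filippis, Kristensen, Mingione and Strong \cite{DKMS}.

\section{Setting and notation}

For $\xi=(\xi_1,\xi_2)\in\R^{n\times2}$ we write $J\xi:=\xi_1\wedge\xi_2\in\Lambda_2\R^n$, and we denote by $\cG$ the cone of simple $2$-vectors. We have
\begin{equation}\label{J}
|J\xi|\le\tfrac12|\xi|^2,\qquad |J(\xi+\zeta)-J\xi|\le|\xi||\zeta|+\tfrac12|\zeta|^2 .
\end{equation}
Equality holds in the first inequality exactly if $\xi$ is conformal. Moreover $J$ is a null Lagrangian: $\int J(A+D\varphi)-JA\,dx=0$ for compactly supported $\varphi$.

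Let $F:\R^n\times\Lambda_2\R^n\to\R$ be positively homogeneous of degree one in the second variable, with $F,F_z,F_{zz}$ continuous on $\{z\neq0\}$. We assume the growth, continuity and ellipticity conditions
\begin{gather}
\nu|z|\le F(y,z),\qquad F(y,z)+|z||F_z(y,z)|+|z|^2|F_{zz}(y,z)|\le L|z|,\label{F1}\\
|F(y,z)-F(y',z)|\le L_0|y-y'|^\alpha|z|,\label{F2}\\
\int_{B_1}F(y,J(A+D\varphi))-F(y,JA)\,dx\ge\nu\int_{B_1}|J(A+D\varphi)|-|JA|\,dx\label{F3}
\end{gather}
for all $y,y'\in\R^n$, $z\ne0$, $A\in\R^{n\times2}$ and $\varphi\in C_c^\infty(B_1;\R^n)$. Here $0<\nu\le L$, $L_0\ge0$ and $0<\alpha\le1$.

\begin{remark}
By Jensen's inequality, \eqref{F3} holds if $F(y,\cdot)-\nu|\cdot|$ is convex, which is the usual parametric ellipticity. Condition \eqref{F3} is Almgren's ellipticity condition, required only for discs.
\end{remark}

\begin{definition}
A map $u\in W^{1,2}(\Omega;\R^n)$ is a \emph{conformal minimizer} if it satisfies \eqref{conf} and $\cF(u)\le\cF(u+\varphi)$ for every $\varphi\in W^{1,2}(\Omega;\R^n)$ with compact support. Its \emph{regular set} $\Omega_0$ is the largest open set on which $u$ is a $C^1$ immersion. Its \emph{singular set} is $\Sigma:=\Omega\setminus\Omega_0$.
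\end{definition}

Thus branch points count as singular. A \emph{solution of Plateau's problem} for a Jordan curve $\Gamma$ is a minimizer of $\cF$ among all maps in $W^{1,2}(B_1;\R^n)$ whose trace is a continuous, weakly monotone parametrization of $\Gamma$. Conformal solutions are conformal minimizers. Our main result is the following.

\begin{theorem}\label{main}
Let $F$ satisfy \eqref{F1}--\eqref{F3}. There exists $s\equiv s(n,L/\nu,\alpha)\in(0,1)$ such that every conformal minimizer $u$ has the following properties.
\begin{itemize}
\item[(i)] $Du\in W^{\sigma,2}_{loc}(\Omega)$ for all $\sigma<s$.
\item[(ii)] $u\in C^{1,s}_{loc}(\Omega_0)$. If $F$ is smooth on $\{z\ne0\}$, then $u\in C^\infty(\Omega_0)$.
\item[(iii)] For every compact $S\subset\Sigma$ there is $K<\infty$ such that, for all small $r>0$,
\[
\int_{\{\dist(x,S)<r\}}|Du|^2\,dx\le Kr^{2s}\qquad\text{and}\qquad\cH^{2/(1+s)}(u(S))\le K .
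\]
In particular $Du=0$ a.e. on $\Sigma$, and $\dim_{\cH}u(\Sigma)\le\frac{2}{1+s}$.
\end{itemize}
\end{theorem}

If $u\in C(\overline B_1)$ is a conformal solution of Plateau's problem, then $\Gamma\cup u(\Sigma)$ is compact and every other point has finitely many preimages. Away from this set the surface is therefore locally a finite union of embedded $C^{1,s}$ discs.

By a Finsler metric we mean a family of norms $N(y,\cdot)$ which is smooth off the zero section and for which the Hessian of $N(y,\cdot)^2$ is positive definite. For $\xi$ of rank two put $h(\theta):=N(y,\xi_1\cos\theta+\xi_2\sin\theta)$. The Busemann--Hausdorff and the Holmes--Thompson area are the integrals \eqref{func} with
\begin{equation}\label{areas}
F^{b}(y,J\xi)=\Big(\fint_0^{2\pi}h^{-2}\,d\theta\Big)^{-1},\qquad F^{ht}(y,J\xi)=\fint_0^{2\pi}h^2-(h')^2\,d\theta .
\end{equation}
These numbers equal $\pi/|C|$ and $|C^\circ|/\pi$, where $C\subset\R^2$ is the unit ball of $N(y,\xi\,\cdot)$ and $C^\circ$ is its polar body. Hence both are monotone in this norm.

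Let $\cM$ be a closed Finsler manifold, or $\R^n$ with a translation invariant Finsler metric. By \cite[Theorems 1.1, 1.4 and Sections 7, 8]{LW1}, for either area, a Jordan curve which bounds some Sobolev disc in $\cM$ bounds a least area disc $u$ which is quasiconformal. This means that $|Du|^2\le Q|JDu|$ a.e. for some $Q$. Every such disc is continuous in $B_1$.

\begin{theorem}\label{finsler}
There exists $\delta\equiv\delta(\cM)>0$ with the following property. Let $u:B_1\to\cM$ be a quasiconformal least area disc for one of the areas \eqref{areas}. Then there is a relatively closed set $\Sigma\subset B_1$ such that $Du=0$ a.e. on $\Sigma$, $\dim_{\cH}u(\Sigma)\le2-\delta$, and each point of $B_1\setminus\Sigma$ has a neighbourhood which $u$ maps homeomorphically onto a smooth embedded surface.
\end{theorem}

The last result shows that one cannot add $|\Sigma|=0$ to Theorem \ref{main}.

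\begin{theorem}\label{example}
There exist $n$, a smooth Jordan curve $\Gamma\subset\R^n$ and a norm $F$ on $\Lambda_2\R^n$, smooth off the origin and with $F-\nu|\cdot|$ convex for some $\nu>0$, such that the following holds. Let $E_0\subset\R^2$ be a compact connected set with more than one point and with connected complement. Then there are a homothetic copy $E\subset B_1$ of $E_0$ and a conformal solution $u$ of Plateau's problem for $\Gamma$ with $u=0$ on $E$ and $\Sigma=E$.

If $E_0$ is a Jordan arc all of whose subarcs have positive Lebesgue measure, then $u$ is not of class $C^\infty$ near any point of $E$.
\end{theorem}

For the existence of such arcs see \cite[Chapter 8]{Sagan}. We do not determine the best $s$ in Theorem \ref{main} or the least $n$ in Theorem \ref{example}. We also do not claim that the integrand in Theorem \ref{example} is a Finsler area.

\subsubsection*{Conventions}
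$B_r(x)$ is an open disc in $\R^2$, and $(v)_{x,r}$ is the mean value of $v$ on it. We write
\[
e_v(x,r):=\fint_{B_r(x)}|Dv-(Dv)_{x,r}|^2,\qquad a_v(x,r):=\inf_{\ell\text{ affine}}\frac1{r^2}\fint_{B_r(x)}|v-\ell|^2 .
\]
Both are squares of seminorms in $v$, and $a_v\le c\,e_v$ by Poincar\'e's inequality. In the proof of Theorem \ref{main} we divide $F$ by $\nu$, so that $\nu=1$. There, $c$ denotes constants which depend only on $n,L,\alpha$. Constants denoted by $K$ may also depend on $F$, $u$ and the subsets or cut-off functions which have been fixed, but not on radii or centres.

\section{A priori estimates}

In this and the next section $u$ is a conformal minimizer. We define
\[
f(y,\xi):=F(y,J\xi)+\tfrac12|\xi|^2-|J\xi| .
\]
By \eqref{J} we have $f(y,\xi)\ge F(y,J\xi)$, with equality for conformal $\xi$. Therefore $u$ minimizes $\int f(u,Du)\,dx$ with respect to compactly supported variations. The function $f$ is homogeneous of degree two in $\xi$. By \eqref{F1}, \eqref{F3} and approximation,
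\begin{equation}\label{qc}
\tfrac12|\xi|^2\le f(y,\xi)\le\tfrac L2|\xi|^2,\qquad\int_Bf(y,A+D\varphi)-f(y,A)\,dx\ge\frac12\int_B|D\varphi|^2\,dx
\end{equation}
for every disc $B$ and every $\varphi\in W^{1,2}_0(B;\R^n)$.

\begin{lemma}\label{taylor}
Let $0<\tau<\frac12$ and $|JA|>\tau|A|^2$. Then $f(y,\cdot)$ is of class $C^2$ on $\{|\xi-A|\le\tau|A|/4\}$, with $|D^2_\xi f|\le c(\tau)$ there. The function
$g(\zeta):=f(y,A+\zeta)-f(y,A)-D_\xi f(y,A)\zeta$ satisfies
\[
|g(\zeta+\zeta')-g(\zeta)|\le c(\tau)(|\zeta|+|\zeta'|)|\zeta'|\qquad\text{for all }\zeta,\zeta' .
\]
In particular $|g(\zeta)|\le c(\tau)|\zeta|^2$.
\end{lemma}

\begin{proof}
By \eqref{F1}, $f(y,\cdot)$ is locally Lipschitz with $|D_\xi f|\le c|\xi|$, and $|D_\xi^2f|\le c|\xi|^2/|J\xi|$ wherever $J\xi\ne0$. On the indicated ball \eqref{J} gives $|J\xi|\ge\tau|A|^2/2$, which proves the first claim. It follows that $|Dg(\zeta)|\le c(\tau)|\zeta|$ for $|\zeta|\le\tau|A|/4$. For almost all other $\zeta$ we have $|Dg(\zeta)|\le c(|A|+|\zeta|)\le c(\tau)|\zeta|$.
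\end{proof}

By \eqref{qc}, $u$ is a quasi-minimum of the Dirichlet integral with constant $L$. The higher integrability theorem of Giaquinta and Giusti, which rests on Gehring's lemma (see \cite[Chapter 6]{Giusti}), gives $q\equiv q(n,L)>2$ such that
\[
\Big(\fint_{B_r}|Du|^q\,dx\Big)^{2/q}\le c\fint_{B_{2r}}|Du|^2\,dx\qquad\text{whenever }B_{2r}\Subset\Omega .
\]
By Morrey's inequality $u\in C^{0,\gamma}_{loc}(\Omega)$ with $\gamma:=1-2/q$, and
\begin{equation}\label{osc}
\big(\diam u(B_r)\big)^2\le c\int_{B_{2r}}|Du|^2\,dx .
\end{equation}
We use this to compare $u$ with the solution of a frozen problem.

\begin{lemma}\label{frozen}
There exists $\beta\equiv\beta(n,L,\alpha)\in(0,1)$ such that the following holds. If $\Omega'\Subset\Omega$, $B_r\equiv B_r(x_0)\subset\Omega'$, $r\le1$ and $w\in u+W_0^{1,2}(B_r;\R^n)$, then
\[
\int_{B_r}f(u(x_0),Du)\,dx\le\int_{B_r}f(u(x_0),Dw)\,dx+Kr^{2\beta}\int_{B_r}|Du|^2\,dx .
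\]
\end{lemma}

\begin{proof}
Put $y_0:=u(x_0)$ and $f_0:=f(y_0,\cdot)$. Choose $K_0\ge1$, depending only on $u$ and $\Omega'$, such that $|u-y_0|\le m:=K_0r^\gamma$ on $B_r$. By \eqref{qc} and the lower semicontinuity of quasiconvex integrals, $\int_{B_r}f_0(Dv)\,dx$ has a minimizer $v$ in $u+W^{1,2}_0(B_r;\R^n)$. It satisfies $\int_{B_r}|Dv|^2\le L\int_{B_r}|Du|^2$, and it suffices to treat $w=v$.

Let $T(t):=\int_{\{|v-y_0|>t\}}|Dv|^2\,dx$. For $t\ge m$, the composition of $v$ with the radial retraction onto $\{|y-y_0|\le t\}$ has the same boundary values as $v$. With $\lambda:=\sqrt{2L}$, minimality and \eqref{qc} give
\[
T(t)\le L\int_{\{|v-y_0|>t\}}\frac{t^2|Dv|^2}{|v-y_0|^2}\,dx\le L\big(T(t)-T(\lambda t)\big)+\tfrac12T(\lambda t).
\]
Thus $T(\lambda t)\le\frac{L-1}{L-1/2}T(t)$. By iteration, $T(t)\le c(m/t)^\kappa\int_{B_r}|Du|^2\,dx$ for $t\ge m$, with $\kappa\equiv\kappa(L)>0$.

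We have $|f(y,\xi)-f_0(\xi)|\le\min\{L,L_0|y-y_0|^\alpha\}|\xi|^2$. Since $\int_{B_r}f(u,Du)\le\int_{B_r}f(v,Dv)$, it follows that
\[
\int_{B_r}f_0(Du)-f_0(Dv)\,dx\le K\big(t^\alpha+(m/t)^\kappa\big)\int_{B_r}|Du|^2\,dx .
\]
Take $t=K_0r^{\gamma/2}$ and $\beta=\frac\gamma4\min\{\alpha,\kappa\}$.
\end{proof}

In the next estimate the matrix $A$ is arbitrary. It need not be conformal or of rank two.

\begin{lemma}[Caccioppoli inequality]\label{cacc}
Let $B_{2r}\equiv B_{2r}(x_0)\subset\Omega'\Subset\Omega$ with $2r\le1$. For every affine map $\ell$ with gradient $A$,
\[
\fint_{B_r}|Du-A|^2\,dx\le\frac c{r^2}\fint_{B_{2r}}|u-\ell|^2\,dx+Kr^{2\beta}\fint_{B_{2r}}|Du|^2\,dx ,
\]
where $c$ and $K$ do not depend on $\ell$.
\end{lemma}

\begin{proof}
Let $r\le\rho<R\le2r$. Take $\eta\in C_c^\infty(B_R)$ with $0\le\eta\le1$, $\eta=1$ on $B_\rho$ and $|D\eta|\le2/(R-\rho)$. Put $\varphi:=\eta(u-\ell)$, $\psi:=(1-\eta)(u-\ell)$ and
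\[
I:=\int_{B_R\setminus B_\rho}|Du-A|^2\,dx+\frac1{(R-\rho)^2}\int_{B_{2r}}|u-\ell|^2\,dx .
\]
Then $\int_{B_R}|D\psi|^2+\int_{B_R\setminus B_\rho}|D\varphi|^2\le cI$. We claim that
\begin{equation}\label{hole}
\int_{B_\rho}|Du-A|^2\,dx\le cI+Kr^{2\beta}\int_{B_{2r}}|Du|^2\,dx .
\end{equation}
Since $\int_{B_R}|\ell-(\ell)_{x_0,R}|^2=\frac14R^2|A|^2|B_R|$, Poincar\'e's inequality for $u$ gives an absolute constant $c_P\ge1$ with
\begin{equation}\label{A}
|A|^2|B_R|\le c_P\Big(\int_{B_R}|Du|^2\,dx+I\Big).
\end{equation}
We fix $\tau:=1/(8Lc_P)$ and distinguish two cases.

\smallskip\noindent
\textbf{The case $|JA|\le\tau|A|^2$.} We use conformality, and compare $u$ with $\ell+\psi$ in the original functional. By \eqref{F1}, \eqref{J} and Young's inequality,
\[
\frac12\int_{B_R}|Du|^2\,dx=\int_{B_R}|JDu|\,dx\le L\int_{B_R}|J(A+D\psi)|\,dx\le2L\tau|A|^2|B_R|+\frac L\tau\int_{B_R}|D\psi|^2\,dx .
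\]
By \eqref{A} the right hand side is at most $\frac14\int_{B_R}|Du|^2+cI$. Hence $\int_{B_R}|Du|^2\le cI$. A second use of \eqref{A} gives \eqref{hole}.

\smallskip\noindent
\textbf{The case $|JA|>\tau|A|^2$.} Here we argue as in \cite{Evans}. Let $g$ be the function of Lemma \ref{taylor} with $y=u(x_0)$. We use \eqref{qc}, then the fact that $D\varphi=Du-A$ on $B_\rho$, and finally Lemma \ref{frozen} with $w=\ell+\psi$. The linear terms cancel, and we get
\begin{align*}
\frac12\int_{B_R}|D\varphi|^2\,dx&\le\int_{B_R}g(D\varphi)\,dx\le\int_{B_R}g(Du-A)\,dx+cI\\
&\le\int_{B_R}g(D\psi)\,dx+cI+Kr^{2\beta}\int_{B_{2r}}|Du|^2\,dx .
\end{align*}
Since $g(D\psi)\le c|D\psi|^2$, this gives \eqref{hole}.

\smallskip
Now add $c\int_{B_\rho}|Du-A|^2$ to both sides of \eqref{hole} and divide by $1+c$. The iteration lemma \cite[Lemma 6.1]{Giusti} completes the proof.
\end{proof}

\section{A fractional improvement}\label{sec:frac}

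After integration over the centres, $e_u(\cdot,r)$ detects all frequencies above $1/r$, whereas $a_u(\cdot,r)$ mainly detects those comparable to $1/r$. Lemma \ref{cacc} bounds the first quantity by the second. This forces the high frequencies to decay at a power rate.

\begin{lemma}\label{frac}
There exists $s\equiv s(n,L,\alpha)\in(0,\beta/4]$ such that, for every $\Omega''\Subset\Omega$ and all sufficiently small $h\in\R^2$,
\[
\int_{\Omega''}|Du(x+h)-Du(x)|^2\,dx\le K|h|^{2s}.
\]
\end{lemma}

\begin{proof}
Let $\eta\in C_c^\infty(\Omega)$ equal $1$ near $\overline{\Omega''}$, and let $w:=\eta u\in W^{1,2}(\R^2;\R^n)$. Choose $\Omega'\Subset\Omega$ and $r_0\le\frac12$ such that $\Omega'$ contains the $3r_0$-neighbourhood of $\spt\eta$.

Let $r\le r_0$ and $\dist(x,\spt\eta)<r$. The map $v:=w-\eta(x)u$ has gradient $(\eta-\eta(x))Du+u\otimes D\eta$. Poincar\'e's inequality for $u\otimes D\eta$ therefore gives
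\[
e_v(x,r)+a_v(x,2r)\le c\,e_v(x,2r)\le Kr^2\fint_{B_{2r}(x)}|u|^2+|Du|^2 .
\]
Combining this with Lemma \ref{cacc}, multiplied by $\eta(x)^2$, we obtain
\[
e_w(x,r)\le c\,a_w(x,2r)+Kr^{2\beta}\fint_{B_{2r}(x)}|u|^2+|Du|^2 .
\]
For all other $x$ we have $e_w(x,r)=0$. Hence
\begin{equation}\label{integrated}
\int_{\R^2}e_w(x,r)\,dx\le c\int_{\R^2}a_w(x,2r)\,dx+Kr^{2\beta}.
\end{equation}

Let $\hat w$ be the unitary Fourier transform of $w$. We introduce the finite measure $d\mu:=|k|^2|\hat w(k)|^2\,dk$ and the function
\[
\Phi(r):=\int\frac{r^2|k|^2}{1+r^2|k|^2}\,d\mu,\qquad\text{for which}\qquad r\Phi'(r)=\int\frac{2r^2|k|^2}{(1+r^2|k|^2)^2}\,d\mu .
\]
Put $m(k):=\fint_{B_1}e^{i\langle k,x\rangle}dx$. The function $1-|m(k)|^2$ is comparable to $|k|^2/(1+|k|^2)$. By Plancherel's theorem,
\[
\int_{\R^2}e_w(x,r)\,dx=\int1-|m(rk)|^2\,d\mu\ge c^{-1}\Phi(r).
\]
Next write $w=w_1+w_2$, where $\hat w_1$ is the restriction of $\hat w$ to $\{|k|\le1/r\}$. Then
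\[
a_w(x,2r)\le c\fint_{B_{2r}(x)}r^2|D^2w_1|^2+r^{-2}|w_2|^2 ,
\]
and consequently
\[
\int_{\R^2}a_w(x,2r)\,dx\le c\int\min\{r^2|k|^2,r^{-2}|k|^{-2}\}\,d\mu\le c\,r\Phi'(r).
\]
Thus \eqref{integrated} implies $\Phi(r)\le c_1r\Phi'(r)+Kr^{2\beta}$, with $c_1\equiv c_1(n,L,\alpha)$.

Let $s:=\min\{1/(2c_1),\beta/4\}$. Then $(r^{-2s}\Phi)'\ge-Kr^{2\beta-2s-1}$ on $(0,r_0]$, and the right hand side is integrable. Integration over $(r,r_0)$ gives $\Phi(r)\le Kr^{2s}$. The assertion follows from
\[
\int_{\R^2}|Dw(x+h)-Dw(x)|^2\,dx=\int|e^{i\langle k,h\rangle}-1|^2\,d\mu\le c\,\Phi(|h|).\qedhere
\]
\end{proof}

\section{Ellipticity of Finsler areas}

We use two theorems of Burago and Ivanov, \cite{BI2} for $F^b$ and \cite{BI1} for $F^{ht}$; see also \cite{LW1}. They state that in every finite dimensional normed space an affine disc has least area among the smooth discs with the same boundary. This is \eqref{F3} with $\nu=0$. A perturbation of the norm improves it.

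By \eqref{areas}, both integrands are smooth on $\cG\setminus\{0\}$. Using a tubular neighbourhood of the Grassmannian, we extend them to smooth, positive, homogeneous functions on $\Lambda_2\R^n\setminus\{0\}$.

\begin{lemma}\label{ell}
Let $N$ be a Finsler metric on $\R^n$ which is independent of $y$ outside a compact set. Then $F^b$ and $F^{ht}$ satisfy \eqref{F1}--\eqref{F3} with $\alpha=1$ and suitable $\nu,L,L_0>0$.
\end{lemma}

\begin{proof}
Conditions \eqref{F1} and \eqref{F2} follow by compactness, and \eqref{F1} implies \eqref{F3} if $JA=0$. Let $JA\ne0$, and fix $y$, which we omit from the notation. The positive constants $\eps,c_i$ below are independent of $y$ and $A$. Let $P$ be the orthogonal projection onto $(A\R^2)^\perp$, and put
\[
z_0:=\frac{JA}{|JA|},\qquad t(z):=|z|-\frac{\langle z,z_0\rangle^2}{|z|},\qquad t(0):=0 .
\]
For small $\eps$, $N_\eps(v)^2:=N(v)^2-\eps|Pv|^2$ defines a smooth norm. Its area integrand $F_\eps$ satisfies $F_\eps(JA)=F(JA)$.

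Let $\xi_1,\xi_2$ be orthonormal, and let $h\ge h_\eps$ be the corresponding functions in \eqref{areas}. Both $\fint(h-h_\eps)$ and $\fint(h_\eps^{-2}-h^{-2})$ are bounded below by a positive multiple of $|P\xi|^2$. Moreover
\[
F^{ht}(J\xi)-F_\eps^{ht}(J\xi)=\fint_0^{2\pi}(h-h_\eps)(h+h''+h_\eps+h_\eps'')\,d\theta .
\]
Here $h_\eps+h_\eps''\ge0$ by convexity, and $h+h''$ has a positive lower bound by the assumption on $N$. If $\theta_1,\theta_2$ are the principal angles between $\xi\R^2$ and $A\R^2$, then
$|P\xi|^2=\sin^2\theta_1+\sin^2\theta_2\ge1-\cos^2\theta_1\cos^2\theta_2=t(J\xi)$. For both areas we conclude that $F-F_\eps\ge c_2t$ on $\cG$.

Let $I$ be the left hand side of \eqref{F3}. The theorems of Burago and Ivanov, applied to $N_\eps$, now give
\begin{equation}\label{tilt}
I\ge c_2\int_{B_1}t(J(A+D\varphi))\,dx .
\end{equation}

Next we claim that
\begin{equation}\label{pointwise}
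F(z)-F_z(z_0)z\ge c_3\big(|z|-\langle z,z_0\rangle\big)-c_4t(z).
\end{equation}
We may assume $|z|=1$. If $\langle z,z_0\rangle\ge0$, then $\frac12|z-z_0|^2=1-\langle z,z_0\rangle\le t(z)$, and the left hand side vanishes to second order at $z_0$. If $\langle z,z_0\rangle<0$, then $|z+z_0|^2\le2t(z)$, and the left hand side equals $F(z)+F(z_0)-F_z(z_0)(z+z_0)$. Since $F$ has a positive lower bound on the unit sphere, Young's inequality gives \eqref{pointwise} in this case too.

Insert $z=J(A+D\varphi)$ in \eqref{pointwise} and integrate. As $J$ is a null Lagrangian, \eqref{tilt} yields
\[
(1+c_4/c_2)\,I\ge c_3\int_{B_1}|J(A+D\varphi)|-|JA|\,dx .\qedhere
\]
\end{proof}

\section{A convex extension lemma}

The following standard fact, compare \cite{Ghomi}, is needed only for Theorem \ref{example}.

\begin{lemma}\label{ext}
Let $\phi$ be smooth near a compact set $C\subset\R^m$. Assume that $D^2\phi$ is positive definite on $C$, and that $\phi(z')>\phi(z)+D\phi(z)(z'-z)$ for distinct $z,z'\in C$. Then there is $\Phi\in C^\infty(\R^m)$ with uniformly positive definite Hessian and $\Phi=\phi$ near $C$.
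\end{lemma}

\begin{proof}
There are $\eps>0$ and a compact neighbourhood $W$ of $C$ such that
\[
\phi(z')\ge q_z(z'):=\phi(z)+D\phi(z)(z'-z)+\eps|z'-z|^2\qquad\text{for }z,z'\in W .
\]
This follows from Taylor's formula near the diagonal, and from continuity away from it. The function $\phi^*:=\sup_{z\in W}q_z$ equals $\phi$ on $W$, and $\phi^*-\eps|\cdot|^2$ is convex. Its mollifications $\phi_j$ thus satisfy $D^2\phi_j\ge2\eps$. Let $\chi\in C_c^\infty(\operatorname{int}W)$ equal $1$ near $C$. Then $\chi(\phi-\phi_j)\to0$ in $C^2$, so we can take $\Phi=\phi_j+\chi(\phi-\phi_j)$ with $j$ large.
\end{proof}

\section{Proof of the regularity theorems}

\subsection{Excess decay}

Let $u$ be a conformal minimizer and fix $\Omega'\Subset\Omega$. For $B_r(x)\subset\Omega'$ we define the relative excess
\[
\Xi(x,r):=\frac{e_u(x,r)}{|(Du)_{x,r}|^2}+r^\beta ,
\]
with $\Xi(x,r):=\infty$ if $(Du)_{x,r}=0$.

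\begin{lemma}\label{decay}
There exists $c_*\equiv c_*(n,L,\alpha)$ with the following property. For every $\theta\in(0,\frac14)$ there is $\eps\in(0,1)$, depending also on $F,u,\Omega'$, such that $\Xi(x,r)<\eps$ implies
\[
e_u(x,\theta r)\le c_*\theta^2\,\Xi(x,r)\,|(Du)_{x,r}|^2 .
\]
\end{lemma}

\begin{proof}
Suppose that the estimate fails for discs $B_{r_k}(x_k)\subset\Omega'$ with $\lambda_k^2:=\Xi(x_k,r_k)\to0$. Write $(Du)_{x_k,r_k}=m_kA_k$ with $m_k>0$ and $|A_k|=1$. Put $y_k:=u(x_k)$ and
\[
v_k(x):=\frac{u(x_k+r_kx)-(u)_{x_k,r_k}-m_kr_kA_kx}{m_kr_k\lambda_k},\qquad x\in B_1 .
\]
Then $\fint_{B_1}|Dv_k|^2\le1$. Along a subsequence $y_k\to y_0$, $A_k\to A$, and $v_k\to v$ weakly in $W^{1,2}$ and strongly in $L^2$. The matrices $A_k+\lambda_kDv_k$ are conformal a.e. and converge to $A$ in $L^2$. Hence $A$ is conformal and $|JA|=\frac12$.

By Lemma \ref{taylor}, $\cA:=D^2_\xi f(y_0,A)$ exists and $|\cA|\le c$. By \eqref{qc}, $\int\cA[D\varphi,D\varphi]\ge\int|D\varphi|^2$ for all $\varphi\in C_c^\infty(B_1;\R^n)$. Let
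\[
g_k(\zeta):=\lambda_k^{-2}\big(f(y_k,A_k+\lambda_k\zeta)-f(y_k,A_k)-\lambda_kD_\xi f(y_k,A_k)\zeta\big).
\]
Since $f$ is homogeneous and $r_k^{2\beta}\le\lambda_k^4$, Lemma \ref{frozen} gives
\[
\int_{B_1}g_k(Dv_k+D\varphi)-g_k(Dv_k)\,dx\ge-K\lambda_k^2 .
\]
Fix $\varphi$. On the set $\{|Dv_k|\le\lambda_k^{-1/2}\}$, the continuity of $D^2_\xi f$ at $(y_0,A)$ shows that the integrand equals
\[
\cA[Dv_k,D\varphi]+\tfrac12\cA[D\varphi,D\varphi]+o(1)(1+|Dv_k|),
\]
with $o(1)$ uniform. The complement of this set has measure at most $\pi\lambda_k$. There the integrand is bounded by a fixed multiple of $1+|Dv_k|$, by Lemma \ref{taylor}. In the limit we get
\[
\int_{B_1}\cA[Dv,D\varphi]+\tfrac12\cA[D\varphi,D\varphi]\,dx\ge0 .
\]
Replacing $\varphi$ by $t\varphi$ and letting $t\to0^\pm$, we see that $v$ solves the elliptic system $\operatorname{div}(\cA Dv)=0$ with constant coefficients. Thus $|D^2v|\le c$ on $B_{1/2}$.

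Let $\ell(x):=v(0)+Dv(0)x$. After rescaling, Lemma \ref{cacc} on $B_{2\theta r_k}(x_k)$ yields
\[
\limsup_{k\to\infty}\frac{e_u(x_k,\theta r_k)}{m_k^2\lambda_k^2}\le\limsup_{k\to\infty}\Big(\frac c{\theta^2}\fint_{B_{2\theta}}|v_k-\ell|^2\,dx+\frac{K\lambda_k^2}{\theta^2}\Big)\le c\,\theta^2 .
\]
This is a contradiction if $c_*$ exceeds the last constant.
\end{proof}

\subsection{Choice of constants and iteration}\label{sec:iter}

We fix $\theta\in(0,\frac14)$ with $4c_*\theta^2\le\theta^\beta$ and $2\theta^{\beta/2}\le1$. Then we take $\eps$ from Lemma \ref{decay}, and reduce it so that
\[
\theta^{-1}\sqrt\eps\,\sum_{j\ge0}\theta^{j\beta/4}\le\tfrac12 .
\]
Assume that $B_r(x)\Subset\Omega'$ and $\Xi(x,r)<\eps$. Write $A_j:=(Du)_{x,\theta^jr}$ and $\Xi_j:=\Xi(x,\theta^jr)$. If $\Xi_j<\eps$, then
\[
|A_{j+1}-A_j|\le\theta^{-1}\Xi_j^{1/2}|A_j|\le\tfrac12|A_j|,\qquad \Xi_{j+1}\le(4c_*\theta^2+\theta^\beta)\Xi_j\le\theta^{\beta/2}\Xi_j .
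\]
By induction, $\Xi_j<\theta^{j\beta/2}\eps$ and $\frac12|A_0|\le|A_j|\le2|A_0|$ for all $j$.

The hypothesis $\Xi(x,r)<\eps$ is open in $x$. By Campanato's theorem, $Du$ is therefore of class $C^{0,\beta/4}$ near $x$, and $Du(x)\ne0$. A non-zero conformal matrix has rank two. We have shown that
\begin{equation}\label{crit}
B_r(x)\Subset\Omega'\ \text{ and }\ \Xi(x,r)<\eps\quad\Longrightarrow\quad x\in\Omega_0 .
\end{equation}
Conversely, $\Xi(x,r)\to0$ as $r\to0$ at every $x\in\Omega_0\cap\Omega'$. Since $\Omega'$ is arbitrary, $u\in C^{1,\beta/4}_{loc}(\Omega_0)$.

\subsection{Proof of Theorem \ref{main}}

Let $s$ be the exponent of Lemma \ref{frac}. That lemma implies (i), and Section \ref{sec:iter} gives the first part of (ii).

Suppose that $F$ is smooth and $x_0\in\Omega_0$. The image of a small neighbourhood of $x_0$ is the graph of a $C^{1,s}$ map $w$ over the oriented tangent plane. By the invariance of $\cF$, $w$ is a critical point of the corresponding non-parametric integral, whose integrand is smooth. Applying \eqref{F3} to small normal variations of the tangent plane gives the strict Legendre--Hadamard condition at the base point, and hence nearby. Schauder theory \cite[Chapter 6]{Morrey} shows that $w$ is smooth. In smooth isothermal coordinates on the graph, $u$ is a conformal $C^1$ diffeomorphism between plane domains. Hence $u$ is smooth.

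It remains to prove (iii). Let $S\subset\Sigma$ be compact and choose $\Omega'\Subset\Omega$ containing $S$. Let $r$ be small, in particular such that $(2r)^\beta\le\eps/2$. By \eqref{crit}, every $x\in S$ satisfies $|(Du)_{x,2r}|^2\le\frac2\eps e_u(x,2r)$. Therefore
\begin{equation}\label{sing}
\fint_{B_{2r}(x)}|Du|^2\le\Big(1+\frac2\eps\Big)e_u(x,2r)\qquad\text{for all }x\in S .
\end{equation}
Let $x_1,\dots,x_m$ be a maximal $r$-separated subset of $S$. Then $m\le Kr^{-2}$, the discs $B_r(x_i)$ cover $S$, and the discs $B_{2r}(x_i)$ have bounded overlap. By \eqref{sing}, Jensen's inequality and Lemma \ref{frac},
\[
\sum_{i=1}^m\int_{B_{2r}(x_i)}|Du|^2\,dx\le K\fint_{B_{4r}(0)}\int_{\Omega'}|Du(x+h)-Du(x)|^2\,dx\,dh\le Kr^{2s}.
\]
This is the first estimate in (iii).

Put $d_i:=\diam u(B_r(x_i))$. By \eqref{osc} we have $\sum d_i^2\le Kr^{2s}$. With $d:=2/(1+s)$, H\"older's inequality gives
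\[
\sum_{i=1}^md_i^{\,d}\le m^{1-d/2}\Big(\sum_{i=1}^md_i^2\Big)^{d/2}\le Kr^{d-2+sd}=K .
\]
Letting $r\to0$ we obtain $\cH^d(u(S))\le K$. Finally, $\Sigma$ is a countable union of compact sets. \qed

\subsection{Proof of Theorem \ref{finsler}}

Let $\Sigma$ be the set of points which have no neighbourhood of the asserted kind. It is relatively closed, and the other claims are local.

If $\cM$ is closed, choose finitely many charts onto $\{|y|<3\}$ such that the sets $\{|y|<1\}$ cover $\cM$. In each chart take $\Lambda$ with $N(y,v)\le\Lambda|v|$ for $|y|\le2$. Take also a cut-off function $0\le\chi\le1$ which is supported in $\{|y|<2\}$ and equals $1$ on $\{|y|\le1\}$. Then
\[
\widetilde N(y,v)^2:=\chi(y)N(y,v)^2+(1-\chi(y))\Lambda^2|v|^2
\]
defines a Finsler metric on $\R^n$ to which Lemma \ref{ell} applies. The radial retraction onto $\{|y|\le2\}$ does not increase the length of tangent vectors, measured with $\widetilde N$ in the domain and with $N$ in the image. So it does not increase area.

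By continuity, each point of $B_1$ lies in a disc $B\Subset B_1$ which $u$ maps into one of the sets $\{|y|<1\}$. Composing competitors with the retraction, we see that $u|_B$ minimizes the $\widetilde N$-area with respect to all compactly supported variations in $\R^n$. In the translation invariant case this holds directly with $\widetilde N=N$.

Consider the measurable metric which equals $Du^TDu$ where $Du\ne0$, and the identity elsewhere. It has bounded eccentricity. By the measurable Riemann mapping theorem there is a quasiconformal homeomorphism $\psi:B\to B$ such that $u\circ\psi$ satisfies \eqref{conf}. Quasiconformal changes of parameters preserve null sets, finiteness of the Dirichlet integral and the value of $\cF$, see \cite{AIM}. Hence $u\circ\psi$ is a conformal minimizer.

If $\Sigma'$ is its singular set, then $\Sigma\cap B\subset\psi(\Sigma')$ by Theorem \ref{main}(ii). Part (iii) now gives the assertion. Only finitely many integrands occur, so $\delta$ depends only on $\cM$. \qed

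\section{Proof of Theorem \ref{example}}

We first construct a Lipschitz immersion of the cylinder $\R/\mathbb Z\times(0,1]$ which at height $y$ has size $y$ and oscillates with frequency $1/y$. Frequencies which grow without bound are familiar from counterexamples to unique continuation \cite{Plis}. Here a hyperbolic automorphism of the torus keeps the tangent planes in a compact part of a smooth manifold. We then fit the integrand to the surface, in the tradition of \cite{SY}; for a recent polyconvex example in the plane see \cite{GT}. The last step, the use of the Riemann mapping theorem to prescribe $E$, is taken from \cite{CR}.

\subsection{A foliated manifold}

Let $\Theta=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $\lambda>1$ and $\lambda^{-1}$. Write $(1,0)=e_++e_-$ with $\Theta e_\pm=\lambda^{\pm1}e_\pm$. On
\[
\widetilde M:=\R^2/\mathbb Z^2\times(0,\infty)\times\R\ni(\theta,y,\tau)
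\]
we consider the diffeomorphism and the two commuting vector fields
\[
G(\theta,y,\tau):=(\Theta\theta,\lambda y,\lambda^{-2}\tau),\qquad\partial_1:=\langle e_++\tau e_-,\nabla_\theta\rangle,\qquad\partial_2:=\partial_y .
\]
They satisfy $G_*\partial_j=\lambda\partial_j$. The quotient $M:=\widetilde M/\langle G\rangle$ is a four dimensional manifold, on which we fix a Riemannian distance $d$. For $a>0$, the invariant set $\{|\tau|y^2\le a\}$ projects to a compact set $M_a\subset M$.

Let $\cE$ be the space of all $h\in C^\infty(\widetilde M)$ with $h\circ G=\lambda h$. For example, $y\in\cE$. If $h\in\cE$, then $h/y$, $\partial_1h$ and $\partial_2h$ are functions on $M$. A smooth function with compact support in an open set which projects injectively to $M$ extends, by equivariance and by zero, to an element of $\cE$. We use this extension without further comment.

A \emph{form} is an element $\sigma=\sum h_j\wedge k_j$ of $\Lambda^2\cE$, and we say that it is \emph{built from} the functions $h_j,k_j$. It defines the function
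\[
[\sigma]:=\sum\partial_1h_j\,\partial_2k_j-\partial_2h_j\,\partial_1k_j\qquad\text{on }M .
\]
Suppose that $X=(X^1,\dots,X^n)$ is a basis of a subspace $\cV\subset\cE$, and put
\[
Z:=\partial_1X\wedge\partial_2X:M\to\cG .
\]
Then $\cV$ is identified with the dual of $\R^n$. Each $\sigma\in\Lambda^2\cV$ becomes a linear functional on $\Lambda_2\R^n$, and $\sigma(Z(p))=[\sigma](p)$.

\begin{lemma}\label{forms}
There is a finite subset of $\cE$ such that every finite dimensional $\cV$ containing it has the following properties.
\begin{itemize}
\item[(a)] There is $\omega\in\Lambda^2\cV$ with $\omega(Z)=1$ on $M_2$.
\item[(b)] There are $c_0>0$ and $b_p\in\Lambda^2\cV$, depending smoothly on $p\in M_2$, such that
\[
b_p(v\wedge\partial_jX(p))=0,\qquad b_p(Z(q))\ge c_0\,d(p,q)^2
\]
for all $v\in\R^n$, $j=1,2$ and $p,q\in M_2$.
\item[(c)] $Z$ is an embedding of $M_2$.
\item[(d)] The set $\cK:=Z(M_1)$ satisfies $\cG\cap\conv\cK=\cK$.
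\end{itemize}
\end{lemma}

\begin{proof}
The finite set consists of the functions introduced in Steps 1--3.

\smallskip\noindent
\textbf{Step 1: the form $\omega$.} Let $\vartheta$ be the constant $1$-form on the torus with $\vartheta(e_+)=1$ and $\vartheta(e_-)=0$. Then $G^*\vartheta=\lambda\vartheta$. Choose finitely many smooth functions $\eta_j$ on $M$, supported in small coordinate balls, with $\sum\eta_j^2=1$ near $M_2$. On the preimage of the $j$-th ball choose $x_j$ with $dx_j=\vartheta$ and $x_j\circ G=\lambda x_j$. The functions $h_j:=\eta_jx_j$, $k_j:=\eta_jy$ and $a:=\sum\eta_j^2x_j$ belong to $\cE$. Over a neighbourhood of $M_2$ they satisfy
\[
\sum h_j\,dk_j-k_j\,dh_j=a\,dy-y\,\vartheta .
\]
Exterior differentiation gives $2\sum dh_j\wedge dk_j-da\wedge dy=\vartheta\wedge dy$. Hence $\omega:=2\sum h_j\wedge k_j-a\wedge y$ satisfies $[\omega]=1$ near $M_2$. This proves (a).

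\smallskip\noindent
\textbf{Step 2: local forms.} Around a lift of a given point of $M_2$ choose centred coordinates $(w,t)\in\mathbb C\times\R^2$ in which $\partial_1,\partial_2$ are the derivatives with respect to $\operatorname{Re}w$ and $\operatorname{Im}w$. Put $\varrho^2:=|w|^2+|t|^2$. Let $\eps$ be so small that $\{\varrho<3\eps\}$ projects injectively to $M$ and $[\omega]=1$ there. Let $U$ and $U'$ be the projections of $\{\varrho<2\eps\}$ and $\{\varrho<\eps/4\}$.

We multiply the real and imaginary parts of $w$, $w^2$, $t_1w$, $t_2w$ by a cut-off function which equals $1$ on $U$, and so obtain eight elements of $\cE$. For $p=(w^p,t^p)\in U'$ let $\kappa_p$ be the sum of $\operatorname{Re}\phi\wedge\operatorname{Im}\phi$ over the three functions
\[
\phi=w^2-2w^pw,\qquad\phi=(t_1-t_1^p)w,\qquad\phi=(t_2-t_2^p)w ,
\]
cut off in the same way. The derivatives $\partial_j\phi$ vanish at $p$, and
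\begin{equation}\label{kappa}
[\kappa_p]=4|w-w^p|^2+|t-t^p|^2\qquad\text{on }U .
\end{equation}

Next let $\psi$ be smooth and non-decreasing, with $\psi=0$ on $[0,\eps/2]$ and $\psi=1$ on $[\eps,\infty)$. We extend $\Psi(w,t):=(\psi(\varrho)w,t)$ to $\widetilde M$ by equivariance and by the identity. This map preserves $t$. Its Jacobian with respect to $w$ is $\psi(\psi+\psi'|w|^2/\varrho)\ge0$.

Let $\chi$ be a smooth function supported in $[0,\eps/2)$ with $\chi=1$ on $[0,\eps/4]$. In $\omega$ we replace every function $h$ by
\[
h\circ\Psi-\chi(\varrho)\,h(0,t)\in\cE ,
\]
and call the resulting form $\sigma$. On $\{\varrho<\eps/2\}$ the new functions equal $(1-\chi(\varrho))h(0,t)$. Their gradients in $w$ are parallel, so $[\sigma]=0$ there. In the rest of the chart $[\sigma]$ is the Jacobian computed above. Thus
\begin{equation}\label{sigma}
[\sigma]\ge0\ \text{ on }M_2,\qquad[\sigma]=1\ \text{ on }M_2\setminus U,
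\end{equation}
and $\sigma$ is built from functions which vanish on $U'$. By \eqref{kappa} and \eqref{sigma}, the forms $\kappa_p+C\sigma$ satisfy (b) for $p\in U'$, if $C$ is a sufficiently large constant.

\smallskip\noindent
\textbf{Step 3: patching.} Cover $M_2$ by finitely many such sets $U_i'$. Denote the corresponding objects by $U_i,\kappa_p^i,\sigma_i,C_i$. Choose $\chi_i\in C_c^\infty(U_i')$ with $\sum\chi_i^2=1$ near $M_2$. Then $b_p:=\sum\chi_i(p)^2(\kappa_p^i+C_i\sigma_i)$ satisfies (b).

Let $\omega_i$ be obtained from $\omega$ by multiplying each of its functions by $\chi_i$. Since
\[
2\,d(\chi_ih)\wedge d(\chi_ik)=d\big(\chi_i^2(h\,dk-k\,dh)\big),
\]
we have $\sum[\omega_i]=1$ on $M_2$.

By (b), $b_p(Z(q))>0=b_p(Z(p))$ for $q\ne p$, so $Z$ is injective on $M_2$. Now work on $U_i$. Write $h+\mathrm ik=w$ and $h'+\mathrm ik'=\phi$, where $\phi$ is one of $w^2,t_1w,t_2w$. Then
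\begin{equation}\label{brackets}
\begin{gathered}
{[h\wedge k]}=1,\qquad[h'\wedge k']=|\phi_w|^2,\\
[h\wedge k']=-[k\wedge h']=\operatorname{Re}\phi_w,\qquad[h\wedge h']=[k\wedge k']=-\operatorname{Im}\phi_w .
\end{gathered}
\end{equation}
The derivative $\phi_w$ equals $2w$, $t_1$ or $t_2$. Hence the coordinates on $U_i$ are linear functions of $Z$, and $Z$ is an immersion. This proves (c).

\smallskip\noindent
\textbf{Step 4: the convex hull.} Let $z=\sum_l\mu_lZ(p_l)$ be simple, where $p_l\in M_1$, $\mu_l>0$ and $\sum\mu_l=1$. For all $h,k,h',k'\in\cV$ we have Pl\"ucker's relation
\begin{equation}\label{pluecker}
(h\wedge k)(z)\,(h'\wedge k')(z)=(h\wedge h')(z)\,(k\wedge k')(z)-(h\wedge k')(z)\,(k\wedge h')(z).
\end{equation}
Since $\sum\omega_i(z)=1$, we can fix $i$ with $\omega_i(z)\ne0$. If $h,k$ are supported in $U_i'$ and $h',k'$ vanish on $U_i'$, then the right hand side of \eqref{pluecker} is zero. Summation gives $\omega_i(z)\sigma_i(z)=0$, and so $\sigma_i(z)=0$. By \eqref{sigma}, all $p_l$ lie in $U_i$.

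Inserting \eqref{brackets} into \eqref{pluecker}, we now get
\[
\sum_l\mu_l|\phi_w(p_l)|^2=\Big|\sum_l\mu_l\phi_w(p_l)\Big|^2\qquad\text{for }\phi=w^2,\ t_1w,\ t_2w .
\]
By strict convexity $\phi_w(p_l)$ is independent of $l$. Hence all $p_l$ coincide, which proves (d).
\end{proof}

We fix such a space $\cV$. We require in addition that it contains $y$, and two functions which equal $\cos2\pi\theta_1$ and $\sin2\pi\theta_1$ on $\{y=1,\ \tau=1\}$.

\subsection{The integrand}

\begin{lemma}\label{integrand}
There is a norm $F$ on $\Lambda_2\R^n$, smooth off the origin and with $F-\nu|\cdot|$ convex for some $\nu>0$, such that $F\ge|\omega|$ on $\cG$ and $F=1$ on $\cK$.
\end{lemma}

\begin{proof}
For $z$ near $\cK$ let $Z(p(z))$ be the nearest point of the submanifold $Z(M_2)$. It depends smoothly on $z$. Fix $\Lambda>\max_{p,q\in M_2}b_p(Z(q))$, and define near $\cK$
\[
\phi(z):=\Lambda(\omega(z)-1)-b_{p(z)}(z)+C|z-Z(p(z))|^2 .
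\]
This function vanishes on $Z(M_2)$.

By (b), $b_p$ vanishes at $Z(p)$ and on the tangent space of $\cG$ at $Z(p)$. Hence $b_p(z)=O(|z-Z(p)|^2)$ for $z\in\cG$ near $Z(p)$, uniformly in $p$. For large $C$ we obtain
\begin{equation}\label{near}
\phi\ge0\qquad\text{on }\cG\cap\{\omega=1\},\text{ near }\cK .
\end{equation}

Write $b_{p(z)}(z)=b_{p(z)}(z-Z(p(z)))$. Since $b_p$ vanishes on the tangent space of $Z(M_2)$ at $Z(p)$, we find $D\phi(Z(p))=\Lambda\omega-b_p$. Therefore
\begin{equation}\label{support}
D\phi(Z(p))\big(Z(q)-Z(p)\big)\le-c_0\,d(p,q)^2,\qquad D\phi(Z(p))\big(-Z(q)-Z(p)\big)<0
\end{equation}
for $p\in M_1$ and $q\in M_2$. The first inequality shows that $D^2\phi(Z(p))$ is positive definite on the tangent space of $Z(M_2)$, with a bound independent of $C$. At $Z(p)$, the Hessian of the last term in $\phi$ is $2C$ times the projection onto the normal space. Thus $D^2\phi$ is positive definite on $\cK$ if $C$ is large.

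Extend $\phi$ evenly to a neighbourhood of $\cK^\pm:=\cK\cup(-\cK)$. By \eqref{support}, Lemma \ref{ext} applies on $\cK^\pm$. After symmetrization we get a smooth even function $\Phi$ with uniformly positive definite Hessian and $\Phi=\phi$ near $\cK^\pm$.

Let $T$ be the closure of $\{z\in\cG:\ \omega(z)=1,\ \Phi(z)<0\}$. This set is compact, and by \eqref{near} it does not meet $\cK$. A point of $\conv\cK^\pm$ with $\omega=1$ belongs to $\conv\cK$. By (d), $T$ therefore does not meet $\conv\cK^\pm$.

Mollifying $(\dist(\cdot,\conv\cK^\pm)-\eps)_+$ for small $\eps$, we obtain a smooth, even, convex function $\Phi_1\ge0$ which vanishes on $\conv\cK^\pm$ and is positive on $T$. For large $C'$, the function $\Phi_2:=\Phi+C'\Phi_1$ is non-negative on $\cG\cap\{\omega=1\}$. It vanishes on $\cK^\pm$, and $\Phi_2(0)<0$ by strict convexity.

Let $F$ be the norm with unit ball $\{\Phi_2\le0\}$. Its unit sphere is smooth and has positive principal curvatures, so $F-\nu|\cdot|$ is convex for small $\nu$. We have $F=1$ on $\cK$ and $F\ge1$ on $\cG\cap\{\omega=1\}$. Homogeneity and evenness give $F\ge|\omega|$ on $\cG$.
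\end{proof}

\subsection{The minimizers}

For $x\in\R/\mathbb Z$ and $0<y\le1$ we define
\[
Y(x,y):=X\big((x,0),y,1\big).
\]
These points of $\widetilde M$ project into $M_1$. Since $e_++e_-=(1,0)$, we have $DY=(\partial_1X,\partial_2X)$. By the compactness of $M_1$, and because $y\in\cV$,
\begin{equation}\label{Y}
JDY\in\cK,\qquad|DY|\le C,\qquad|JDY|\ge C^{-1},\qquad C^{-1}y\le|Y|\le Cy .
\end{equation}
By the choice of $\cV$, $Y(\cdot,1)$ parametrizes a smooth Jordan curve $\Gamma$. By \eqref{Y}, the metric induced on $\mathcal C:=\R/\mathbb Z\times(0,1)$ is uniformly equivalent to the flat one. With this metric, $\mathcal C$ is therefore conformally a ring domain of finite positive modulus.

We may assume $0\in E_0$. The modulus of the ring domain $B_1\setminus tE_0$ depends continuously on $t$. It tends to infinity as $t\to0$, and to zero as $tE_0$ approaches $\partial B_1$. So for a suitable $E=tE_0$ there is an orientation preserving conformal map $\pi:B_1\setminus E\to\mathcal C$ under which $E$ corresponds to the end $y=0$. It extends to a homeomorphism from $\partial B_1$ onto $\{y=1\}$. We put
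\[
u:=Y\circ\pi\ \text{ on }\overline B_1\setminus E,\qquad u:=0\ \text{ on }E .
\]
By \eqref{Y}, $u$ is continuous. On $B_1\setminus E$ it is a smooth conformal immersion of finite area. Approximating each component by $(|u^j|-\eps)_+\operatorname{sign}u^j$, we see that $u\in W^{1,2}(B_1;\R^n)$, with $Du=0$ a.e. on $E$. Since $u$ is not injective near any point of $E$, we have $\Sigma=E$.

Let $v$ be any competitor in Plateau's problem for $\Gamma$. By Stokes' theorem, $\int_{B_1}\omega(JDv)\,dx$ equals, up to sign, the integral over $\Gamma$ of a primitive of the constant form $\omega$. To justify this, replace $v$ by the harmonic map with the same trace. Its restrictions to concentric circles converge to the trace uniformly and with bounded variation. Lemma \ref{integrand} and \eqref{Y} now give
\[
\cF(v)\ge\Big|\int_{B_1}\omega(JDv)\,dx\Big|=\int_{B_1}\omega(JDu)\,dx=\cF(u).
\]
Thus $u$ is a conformal solution of Plateau's problem.

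Finally let $E$ be an arc whose subarcs have positive measure. Suppose that $u$ is smooth on an open set $V\subset B_1$ which meets $E$. Then all derivatives of $u$ vanish a.e. on $E\cap V$, and by continuity everywhere on $E\cap V$. Choose an open disc in $V\setminus E$ whose boundary contains a point $x_*\in E\cap V$.

We factor $\pi$ into a conformal map onto a flat cylinder $\R/\mathbb Z\times(0,m)$, with $E$ corresponding to height $0$, followed by a quasiconformal map onto the flat cylinder $\mathcal C$. The height $H$ in the first cylinder is a positive harmonic function on $B_1\setminus E$. By Harnack's inequality, $H(x)\ge C^{-1}|x-x_*|$ on the radius ending at $x_*$. Quasiconformal maps between flat cylinders extend by reflection, so they and their inverses are H\"older continuous up to the boundary. Hence $y\circ\pi\ge C^{-1}H^k$ for some $k<\infty$.

By \eqref{Y}, $|u(x)|\ge C^{-1}|x-x_*|^k$ on that radius. This contradicts the vanishing of all derivatives of $u$ at $x_*$. \qed

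\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi and N. Fusco, Local regularity for minimizers of non convex integrals, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 16 (1989), 603--636.

\bibitem{Almgren} F. J. Almgren, Jr., Existence and regularity almost everywhere of solutions to elliptic variational problems among surfaces of varying topological type and singularity structure, \emph{Ann. of Math.} 87 (1968), 321--391.

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem{BI1} D. Burago and S. Ivanov, On asymptotic volume of Finsler tori, minimal surfaces in normed spaces, and symplectic filling volume, \emph{Ann. of Math.} 156 (2002), 891--914.

\bibitem{BI2} D. Burago and S. Ivanov, Minimality of planes in normed spaces, \emph{Geom. Funct. Anal.} 22 (2012), 627--638.

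\bibitem{CR} P. Creutz and M. Romney, The branch set of minimal disks in metric spaces, arXiv:2008.07413.

\bibitem{DKMS} C. De Filippis, J. Kristensen, G. Mingione and A. Strong, The singular set of minima of multiple integrals, arXiv:2609.11546.

\bibitem{Evans} L. C. Evans, Quasiconvexity and partial regularity in the calculus of variations, \emph{Arch. Rational Mech. Anal.} 95 (1986), 227--252.

\bibitem{Federer} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Ghomi} M. Ghomi, Strictly convex submanifolds and hypersurfaces of positive curvature, \emph{J. Differential Geom.} 57 (2001), 239--271.

\bibitem{Giusti} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{GT} A. Guerra and R. Tione, A singular minimizer of a smooth strongly polyconvex functional in two dimensions, arXiv:2609.32404.

\bibitem{HM1} S. Hildebrandt and H. von der Mosel, On two-dimensional parametric variational problems, \emph{Calc. Var. Partial Differential Equations} 9 (1999), 249--267.

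\bibitem{HM2} S. Hildebrandt and H. von der Mosel, Plateau's problem for parametric double integrals. I. Existence and regularity in the interior, \emph{Comm. Pure Appl. Math.} 56 (2003), 926--955.

\bibitem{HM3} S. Hildebrandt and H. von der Mosel, Dominance functions for parametric Lagrangians, in: \emph{Geometric analysis and nonlinear partial differential equations}, Springer, 2003, 297--326.

\bibitem{KM} J. Kristensen and G. Mingione, The singular set of Lipschitzian minima of multiple integrals, \emph{Arch. Ration. Mech. Anal.} 184 (2007), 341--369.

\bibitem{LW1} A. Lytchak and S. Wenger, Area minimizing discs in metric spaces, \emph{Arch. Ration. Mech. Anal.} 223 (2017), 1123--1182.

\bibitem{LW2} A. Lytchak and S. Wenger, Intrinsic structure of minimal discs in metric spaces, \emph{Geom. Topol.} 22 (2018), 591--644.

\bibitem{Mingione} G. Mingione, The singular set of solutions to non-differentiable elliptic systems, \emph{Arch. Ration. Mech. Anal.} 166 (2003), 287--301.

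\bibitem{Morrey} C. B. Morrey, Jr., \emph{Multiple integrals in the calculus of variations}, Springer, 1966.

\bibitem{OM} P. Overath and H. von der Mosel, Plateau's problem in Finsler 3-space, \emph{Manuscripta Math.} 143 (2014), 273--316.

\bibitem{PM} S. Pistre and H. von der Mosel, The Plateau problem for the Busemann--Hausdorff area in arbitrary codimension, \emph{Eur. J. Math.} 3 (2017), 953--973.

\bibitem{Plis} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, \emph{Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys.} 11 (1963), 95--100.

\bibitem{Sagan} H. Sagan, \emph{Space-filling curves}, Springer, 1994.

\bibitem{SY} V. \v Sver\'ak and X. Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals, \emph{Proc. Natl. Acad. Sci. USA} 99 (2002), 15269--15276.

\bibitem{White} B. White, Existence of smooth embedded surfaces of prescribed genus that minimize parametric even elliptic functionals on 3-manifolds, \emph{J. Differential Geom.} 33 (1991), 413--443.

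\end{thebibliography}

\end{document}
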